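\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\na{\nabla}
\newcommand\p{\partial}
\newcommand\e{\varepsilon}
\newcommand\pl{\Delta_p}
\newcommand\cQ{\mathcal Q}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Schauder estimates for the parabolic $p$-Laplacian]
{Second order Schauder estimates for the degenerate parabolic $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{35K92; 35K65; 35B65}

\begin{abstract}
We prove the interior Schauder estimate for $u_t-\pl u=f$, for all $p>2$ and in every dimension. If $f$ is Dini continuous in space and only measurable in time, then $\pl u$ is continuous in space and time, $u_t$ is bounded, and $\na u$ has the optimal H\"older exponent $1/(p-1)$. Small H\"older exponents pass from $f$ to $\pl u$ without loss. These conclusions fail for every modulus of continuity that is not Dini. The main tool is a bound for the time derivative of a $p$-caloric function that is linear in the distance to motions with constant speed.
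\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
For the heat equation, Schauder's theorem says that each term of the equation is as regular as the source. When the diffusion degenerates there is no superposition principle, and no finite dimensional space of polynomials describes the solutions at small scales. It has not been known whether Schauder's theorem survives.

We show that it does for the equation
\begin{equation}\label{pde}\tag{$\mathcal P$}
u_t-\pl u=f\quad\text{in } Q_1=B_1\times(-1,0]\subset\R^n\times\R,
\end{equation}
where $\pl u=\dv(|\na u|^{p-2}\na u)$ and $p>2$. Throughout, $q=p-1$ and $p'=p/q$. The function
\begin{equation}\label{model}
t+\frac{|x_1|^{p'}}{p'}
\end{equation}
solves \eqref{pde} with $f=0$ and has unbounded Hessian. The second order quantity to be estimated is therefore $\pl u$, and the best possible H\"older exponent of $\na u$ in $x$ is $1/q$.

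\subsection{Known results}
For $p=2$, Brandt \cite{Br} and Knerr \cite{Kn} showed that H\"older continuity of $f$ in $x$ alone makes $D^2u$ H\"older continuous in $x$ and $t$. For $p\neq2$, the H\"older continuity of $\na u$ is due to DiBenedetto and Friedman \cite{DF}. The existing Schauder theory for equations of this type concerns $\na u$, see \cite{An} and the references there. Cianchi and Maz'ya \cite{CM} obtained second order estimates in $L^2$.

Three recent results concern the homogeneous and the stationary equation. Lee, Lian, Yun and Zhang \cite{LLYZ} proved that $u_t$ is bounded when $f=0$. Lee and Oh \cite{LO} proved that $p$-harmonic functions are $C^{1,\sigma}$ with $\sigma>1/q$. This settled the elliptic $C^{p'}$ conjecture, whose planar case is due to Ara\'ujo, Teixeira and Urbano \cite{ATU}. Kim and Yun \cite{KY} combined these two facts and proved that $u_t$ is H\"older continuous when $f=0$. Their theorem is the closest to ours. In the negative direction, Li and Zhao \cite{LZ} showed that a continuous source can destroy Lipschitz continuity in time.

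\subsection{Heuristic discussion}
As in the perturbation method of Caffarelli \cite{Ca} and Wang \cite{Wa}, we compare $u$ with solutions $v$ of the homogeneous equation in shrinking cylinders. H\"older continuity of $v_t$ alone leaves at each scale an error which is a small power of the oscillation of $f$. This loses the H\"older exponent, and for a Dini source the errors need not be summable. We need an estimate that is \emph{linear} in the distance from $v$ to the functions $ct+V(x)$, where $V$ is arbitrary.

The function $v_t$ solves a linear equation with the degenerate weight $|\na v|^{p-2}$. This weight cannot be very small where $v_t=\pl v$ stays away from zero. In the elliptic setting that observation is due to Damascelli and Sciunzi \cite{DS}. We turn it into an energy inequality for the truncations of $v_t$, and obtain the linear estimate whenever either $\na v$ or $v_t$ stays away from zero. Accordingly, each scale of the iteration has one of three types:
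\begin{itemize}
\item[(A)] $\na u$ is comparable to its supremum;
\item[(B)] $u$ is close to $ct+V(x)$ with $c\ne0$, and $\na u$ is no larger than in the corresponding multiple of \eqref{model};
\item[(C)] neither of these is known to hold.
\end{itemize}
In cases (A) and (B) the distance to the functions $ct+V(x)$ decays. In case (C) either the next scale is of type (A) or (B), or the gradient decays faster than that of \eqref{model}. The type changes at most twice.

\subsection{Main results}
A \emph{modulus} is a continuous, concave, nondecreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. It is \emph{Dini} if $\Omega(r)=\int_0^r\omega(s)\frac{ds}s$ is finite. We assume that $f$ is bounded and measurable, and that
\begin{equation}\label{mod}
|f(x,t)-f(y,t)|\le\omega(|x-y|)\quad\text{for all $x,y\in B_1$ and a.e. $t$}.
\end{equation}
For $X=(x,t)$ and $Y=(y,s)$ put $d(X,Y)=|x-y|+|t-s|^{1/2}$.

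\begin{thm}\label{thm-A}
Let $n\ge1$ and $p>2$. There is $\beta=\beta(n,p)\in(0,1)$ with the following property. Let $u$ be a bounded weak solution of \eqref{pde}, and let \eqref{mod} hold with a Dini modulus. Then $\pl u$ is a continuous function, and for $X,Y\in Q_{1/2}$
\begin{gather}
|\pl u(X)|\le C,\qquad |\pl u(X)-\pl u(Y)|\le C\omega^*(d(X,Y)),\label{main1}\\
|\na u(X)-\na u(Y)|\le C\big(|x-y|^{\frac1{p-1}}+|t-s|^{\frac1p}\big).\label{main2}
\end{gather}
Here
\[
\omega^*(r)=r^\beta+\int_0^r\frac{\omega(s)}s\,ds+r^\beta\int_{\min(r,1)}^1\frac{\omega(s)}{s^{1+\beta}}\,ds,
\]
and $C$ depends only on $n$, $p$, $\|u\|_\infty$, $\|f\|_\infty$ and $\Omega(1)$. In particular $u_t$ is locally bounded, and $u\in C^1$ if $f$ is continuous.
\end{thm}

\begin{cor}\label{cor}
If $f\in L^\infty(-1,0;C^\alpha(B_1))$ with $0<\alpha<\beta$, then $\pl u\in C^{\alpha,\alpha/2}(Q_{1/2})$, and $|\na u|^{p-2}\na u$ is Lipschitz continuous in $x$, uniformly in $Q_{1/2}$. If $f\in C^{\alpha,\alpha/2}(Q_1)$, then also $u_t\in C^{\alpha,\alpha/2}(Q_{1/2})$.
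\end{cor}

The Dini condition is necessary, even for the first order estimate \eqref{main2}. This differs from the stationary problem, where a bounded source is enough for that estimate.

\begin{thm}\label{thm-B}
Let $n\ge1$, $p>2$, and let $\omega$ be a modulus that is not Dini. There is a bounded weak solution of \eqref{pde} with $|f(X)-f(Y)|\le\omega(|X-Y|)$, such that $u_t$ and $\pl u$ are unbounded near the origin and $\na u(\cdot,0)\notin C^{1/(p-1)}(B_{1/2})$.
\end{thm}

\begin{rem}
We do not determine the best $\beta$. It is at most $1/(p-2)$, because a multiple of $(x_1+t)_+^{(p-1)/(p-2)}$ solves the homogeneous equation. Besides classical theory, the proof of Theorem \ref{thm-A} uses the results of the preprints \cite{LLYZ} and \cite{LO} stated in Theorems \ref{thm-LLYZ} and \ref{thm-LO}. The proof in \cite{LO} is computer assisted.
\end{rem}

Section \ref{sec:tools} collects the known estimates and derives a decay estimate for the gradient. The energy inequality is proved in Section \ref{sec:energy}, and the linear estimate in Section \ref{sec:linear}. Section \ref{sec:step} treats one step of the iteration in the cases (A), (B) and (C). In Section \ref{sec:main} we prove Theorem \ref{thm-A} and Corollary \ref{cor}, and in Section \ref{sec:example} we prove Theorem \ref{thm-B}.

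\section*{Notation}
A constant is \emph{universal} if it depends only on $n$ and $p$. We write
\[
Q_r^\lambda=B_r\times(-\lambda^{2-p}r^2,0],\qquad Q_r=Q_r^1,\qquad D_r=B_r\times(-r^{p'},0].
\]
Thus $D_r=Q_r^\lambda$ for $\lambda=r^{1/q}$. Translates by $X$ are denoted by $Q_r^\lambda(X)$ and $D_r(X)$. The \emph{excess} of $u$ in a cylinder $Q$ of height $T$, with respect to the speed $c\in\R$, is
\[
E(u,Q,c)=\frac1T\sup_{(x,t),(x,s)\in Q}|u(x,t)-u(x,s)-c(t-s)|.
\]
To \emph{normalize} $u$ in $Q_r^\lambda$ means to pass to the function
\begin{equation}\label{scale}
\tilde u(x,t)=\frac{u(rx,\lambda^{2-p}r^2t)}{\lambda r},\qquad (x,t)\in Q_1.
\end{equation}
This preserves the form of \eqref{pde}. The gradient is divided by $\lambda$, while $u_t$, $f$, $c$ and $E$ are divided by $M=\lambda^q/r$.

\section{Preliminaries and tools: Interior estimates and gradient decay}\label{sec:tools}

\subsection{Interior estimates}
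Weak solutions are understood as in \cite{DB}. If $u$ and $f$ are bounded, then $u$ and $\na u$ are locally H\"older continuous, with bounds in terms of $\|u\|_\infty$ and $\|f\|_\infty$, see \cite[Chapters VIII and IX]{DB}. If $|\na u|,|f|\le\Lambda$ in $Q_1$, then testing with a fixed function of $x$ bounds the oscillation of $u$. Hence, for some $\alpha_0>0$,
\begin{equation}\label{DF}
\osc_{Q_1}u+[\na u]_{C^{\alpha_0}(Q_{1/2})}\le C(n,p,\Lambda).
\end{equation}
We also use the elliptic interior $C^{1,\alpha_0}$ estimate \cite{DB83}, and in particular the bound
\begin{equation}\label{ell}
\sup_{B_r}|\na V|\le C\Big(\frac1r\osc_{B_{2r}}V+\big(r\|\pl V\|_{L^\infty(B_{2r})}\big)^{1/q}\Big).
\end{equation}

\begin{thm}[{\cite[Theorem 1.1]{LLYZ}}]\label{thm-LLYZ}
If $v$ is a bounded continuous solution of $v_t=\pl v$ in $Q_1$, then $\|v_t\|_{L^\infty(Q_{1/2})}\le C(n,p,\|v\|_{L^\infty(Q_1)})$.
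\end{thm}

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{LO}}]\label{thm-LO}
Let $n\ge2$. There are universal constants $\sigma_0\in(1/q,1)$ and $C$ such that, for bounded $V\in W^{1,p}(B_1)$,
\begin{itemize}
\item[(i)] $[\na V]_{C^{\sigma_0}(B_{1/2})}\le C\|V\|_\infty$ if $\pl V=0$;
\item[(ii)] $[\na V]_{C^{1/q}(B_{1/2})}\le C(\|V\|_\infty+\|\pl V\|_\infty^{1/q})$ if $\pl V$ is bounded.
\end{itemize}
\end{thm}

After adding a dummy variable we may assume that $n\ge2$ and that $u$ and $f$ do not depend on $x_n$. This will allow us to compare $u$ with solutions of the following kind.

\begin{defn}
A \emph{regular solution} is a smooth solution of $v_t=\pl v$ whose gradient does not vanish and whose time derivative is bounded.
\end{defn}

\subsection{Decay of the gradient}
Fix a universal $\sigma\in(1/q,\sigma_0)$. The elliptic part of the next lemma is the compactness argument of \cite{ATU}.

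\begin{lem}\label{lem:grad}
There is a universal $C_1$ with the following property. If $v$ is a regular solution in $B_R\times(-T,0]$ with $|\na v|\le\Lambda$ and $|v_t|\le N$, then for $r\le R/2$
\[
\sup_{B_r\times(-T,0]}|\na v|\le C_1\Big(|\na v(0)|+\Lambda\Big(\frac rR\Big)^\sigma+(Nr)^{1/q}+\frac{NT}r\Big).
\]
\end{lem}

\begin{proof}
By Theorem \ref{thm-LO}(i) there is $\rho\in(0,1/2)$ such that $|\na V|\le\rho^\sigma/2$ in $B_\rho$ for every $p$-harmonic $V$ with $|\na V|\le1$ in $B_1$ and $\na V(0)=0$. By compactness in $C^1_{loc}$ there is then $\e>0$ such that
\[
|\na V|\le1\text{ and }|\pl V|\le\e^q\text{ in }B_1,\quad|\na V(0)|\le\e
\quad\Longrightarrow\quad\sup_{B_\rho}|\na V|\le\rho^\sigma .
\]
Put $G(r)=\sup_{B_r}|\na v(\cdot,0)|$ and
\[
\lambda=\max\{G(r),\ |\na v(0)|/\e,\ (Nr)^{1/q}/\e\}.
\]
Taking $V=v(r\,\cdot,0)/(\lambda r)$ we get $G(\rho r)\le\rho^\sigma\lambda$. Since $\rho^\sigma\le\rho^{1/q}$, induction on the radii $\rho^jR$ gives
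\[
G(r)\le C\big(|\na v(0)|+\Lambda(r/R)^\sigma+(Nr)^{1/q}\big),\qquad r\le R.
\]
For $t\in(-T,0]$ we have $\osc_{B_{2r}}v(\cdot,t)\le4rG(2r)+2NT$. Now apply \eqref{ell} to $v(\cdot,t)$.
\end{proof}

\section{Energy inequality for the time derivative}\label{sec:energy}
In this section $v$ is a regular solution in $Q_1$ with $|\na v|\le\Lambda$, and constants may depend on $n$, $p$ and $\Lambda$. Put $h=v_t$, $w=|\na v|$ and
\[
A=w^{p-2}I+(p-2)w^{p-4}\na v\otimes\na v,\qquad |\xi|_A^2=A\xi\cdot\xi,\qquad S=\sum_{i=1}^n|\na\p_iv|_A^2 .
\]
Then $w^{p-2}I\le A\le qw^{p-2}I$ and $|\na w|_A^2\le S$. The functions $h$ and $\p_iv$ are annihilated by $\mathcal L=\p_t-\dv(A\na\,\cdot\,)$. From $h=\operatorname{tr}(AD^2v)$ we get $h^2\le Cw^{p-2}S$, and therefore
\begin{equation}\label{key}
|h|\,|\xi|\le C\,|\xi|_A\sqrt S\qquad\text{for all }\xi\in\R^n.
\end{equation}
The left side contains no weight. The next lemma controls both factors on the right.

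\begin{lem}\label{lem:cacc}
Let $z=(h-k)_+$ with $k\in\R$, or let $z\equiv1$. If $0\le\eta\le1$ is smooth and vanishes near the parabolic boundary of $Q_1$, then
\begin{equation}\label{cacc}
\sup_t\int z^2\eta^2+\iint\big(|\na z|_A^2+z^2S\big)\eta^2\le C\iint z^2\big(|\na\eta|^2+|\eta_t|\big).
\end{equation}
\end{lem}

\begin{proof}
We have $\mathcal L(z^2)=-2|\na z|_A^2$. Testing with $\eta^2$ gives \eqref{cacc} without the term $z^2S$. Since $\mathcal L(w^2)=-2S$,
\[
\mathcal L(w^2z^2)=-2z^2S-2w^2|\na z|_A^2-8wz\,A\na w\cdot\na z\le-z^2S+14\Lambda^2|\na z|_A^2 .
\]
Testing this with $\eta^2$ we obtain
\[
\iint z^2S\eta^2\le C\iint\Big(|\na z|_A^2\eta^2+z^2|\eta_t|+\eta|\na\eta|\big(z^2\sqrt S+z|\na z|_A\big)\Big).
\]
Young's inequality and the first estimate complete the proof.
\end{proof}

We now run De Giorgi's argument, using only levels that are away from zero.

\begin{lem}\label{lem:mass}
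Given $c>0$, $K\ge1$ and $\rho\in(0,1/2]$, there is $\nu>0$ with the following property. Let $k<l$, $[k,l]\cap(-c,c)=\emptyset$, and $h\le k+K(l-k)$ in $Q_\rho$. If $|\{h>k\}\cap Q_\rho|\le\nu$, then $h\le l$ in $Q_{\rho/2}$.
\end{lem}

\begin{proof}
Put
\[
k_j=l-2^{-j}(l-k),\qquad \rho_j=\frac\rho2(1+2^{-j}),\qquad Y_j=|\{h>k_j\}\cap Q_{\rho_j}|.
\]
Fix $j$ and let $\eta$ be a standard cutoff between $Q_{\rho_{j+1}}$ and $Q_{\rho_j}$. Let $z=(h-k_j)_+$, $b=2^{-j-2}(l-k)$ and $\Psi=\min\{1,(z/b-1)_+\}$. Then $\Psi\le z^2/b^2$, and $\Psi=1$ where $h\ge k_{j+1}$. Where $\na\Psi\ne0$ we have $z\ge b$ and $h\in[k,l]$, hence $|h|\ge c$. So \eqref{key} gives
\[
|\na\Psi|\le\frac C{cb^2}\,|\na z|_A\,z\sqrt S .
\]
By \eqref{cacc}, the function $g=\Psi\eta^2$ satisfies
\[
\sup_t\int g+\iint|\na g|\le C16^jY_j,
\]
with $C$ depending also on $c$, $K$ and $\rho$. The H\"older and Sobolev inequalities on each time slice yield
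\[
Y_{j+1}\le\iint g^{1+\frac1n}\le C\Big(\iint|\na g|\Big)\Big(\sup_t\int g\Big)^{\frac1n}\le C(16^jY_j)^{1+\frac1n}.
\]
Thus $Y_j\to0$ if $Y_0$ is small.
\end{proof}

\begin{prop}\label{prop:osc}
Given $c>0$ there are $\rho_0,\vartheta\in(0,1)$ such that
\[
\sup_{Q_1}|h|\ge c\quad\Longrightarrow\quad\osc_{D_{\rho_0}}h\le\vartheta\osc_{Q_1}h .
\]
\end{prop}

\begin{proof}
Replacing $v$ by $-v$ if necessary, we assume that $\mu=\sup h=\sup|h|$. We may assume that $o=\osc_{Q_1}h>0$. Since $o\le2\mu$, all levels in $[\mu-o/4,\mu]$ are at least $c/2$. The function $g=8(\mu-h)/o$ satisfies $0\le g\le8$ and $\mathcal Lg=0$.

Let $\nu$ be given by Lemma \ref{lem:mass} for $c/2$, $K=7$ and $\rho=1/2$. If $|\{g>1\}\cap Q_{1/2}|\le\nu$, that lemma applied to $-v$ gives $g\le2$ in $Q_{1/4}$, and we are done.

Otherwise fix $\rho<1/2$ with $\rho^2|B_{1/2}|\le\nu/2$. There is $t_0\in(-1/4,-\rho^2]$ with $|\{g(\cdot,t_0)>1\}\cap B_{1/2}|\ge\nu$. For $0<b<a\le1$ the function $\varphi=\log^+\frac a{g+b}$ satisfies $\mathcal L\varphi\le-|\na\varphi|_A^2$ weakly. Hence, for a cutoff $\eta=\eta(x)$ and $t\in[t_0,0]$,
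\begin{equation}\label{log}
\int\varphi(\cdot,t)\eta^2+\frac12\int_{t_0}^t\!\int|\na\varphi|_A^2\eta^2\le\int\varphi(\cdot,t_0)\eta^2+C .
\end{equation}

First take $a=1$, $b=\gamma$, and $\eta$ equal to $1$ in $B_{1/2}$ and supported in $B_{3/4}$. If $\gamma$ is small, \eqref{log} gives
\[
\int_{\{g(\cdot,t)\le\gamma\}}\eta^2\le\frac{(\int\eta^2-\nu)\log\frac1\gamma+C}{\log\frac1{2\gamma}}\le\int\eta^2-\frac\nu2 .
\]
Therefore $|\{g(\cdot,t)>\gamma\}\cap B_{3/4}|\ge\nu/2$ for all $t\in[t_0,0]$.

Next take $a=\gamma$, $b=\gamma e^{-m}$ with $m\ge2$, and $\eta=1$ in $B_{3/4}$. Now $\varphi$ vanishes on $\{g>\gamma\}$, and $h\ge c/2$ on $\{\varphi>0\}$. We use Poincar\'e's inequality, then \eqref{key}, and finally \eqref{log} and \eqref{cacc} with $z\equiv1$. With integrals over $B_{3/4}\times(t_0,0)$, this gives
\[
\iint\varphi\le C\iint|\na\varphi|\le C\Big(\iint|\na\varphi|_A^2\Big)^{1/2}\Big(\iint S\Big)^{1/2}\le C\sqrt m .
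\]
Since $\varphi\ge m-\log2$ on $\{g<b\}$, we get $|\{g<b\}\cap Q_\rho|\le Cm^{-1/2}$. Apply Lemma \ref{lem:mass} with $k=\mu-bo/8$, $l=\mu-bo/16$ and $K=2$. Its threshold does not depend on $m$. For large $m$ we obtain $g\ge b/2$ in $Q_{\rho/2}$.

In both cases the oscillation is reduced in a cylinder $Q_s$ of fixed size, and $Q_s\supset D_{s^2}$.
\end{proof}

\section{Linear estimate: Excess vs oscillation of the time derivative}\label{sec:linear}
Part (i) of the next proposition is a weak form of the theorem of Kim and Yun \cite{KY}, and rests on the same two ingredients. Part (ii) is the linear estimate announced in the introduction.

\begin{prop}\label{prop:lin}
Let $v$ be a regular solution in $Q_{1/2}$ with $|\na v|+|v_t|\le\Lambda$, where $\Lambda\ge1$. The following hold with positive constants $C$ and $\gamma$ depending only on $n$, $p$ and $\Lambda$.
\begin{itemize}
\item[(i)] For each $\e>0$ there is $r=r(n,p,\Lambda,\e)\in(0,1/4)$ such that, if $|\na v(0)|\le r^{1/q}$, then
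\[
\sup_{D_r}|\na v|\le Cr^{1/q},\qquad\osc_{D_r}v_t\le\e .
\]
\item[(ii)] Suppose that $|v_t|\ge1/\Lambda$ in $Q_{1/2}$, or that $|\na v|\ge1/\Lambda$ in $Q_{1/2}$. Let $c\in\R$ and $E=E(v,Q_{1/2},c)$. Then
\[
|v_t(0)-c|\le CE,\qquad|v_t(X)-v_t(0)|\le C|X|^\gamma E\quad\text{for }X\in Q_{1/4}.
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $h=v_t$ and $K=\sigma/(\sigma-1/q)$. For $X=(x,t)\in Q_{1/2}$ put
\[
d_X=\min\{\tfrac12-|x|,\ \tfrac14+t\},\qquad r_X=(d_X/2)^K.
\]
If $r\le r_X$ then $(r/d_X)^\sigma\le r^{1/q}$, so Lemma \ref{lem:grad} gives
\begin{equation}\label{bal}
\sup_{D_r(X)}|\na v|\le C\big(|\na v(X)|+r^{1/q}\big),\qquad r\le r_X .
\end{equation}
For $|\na v(X)|^q\le r\le r_X$, normalize $v$ in $D_r(X)$. The time derivative is unchanged, and the gradient is bounded by $2C$. By Proposition \ref{prop:osc}, for every $b>0$ there are $\rho_0,\vartheta\in(0,1)$ such that, for these $r$,
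\begin{equation}\label{dec}
\sup_{D_r(X)}|h|\ge b\quad\Longrightarrow\quad\osc_{D_{\rho_0r}(X)}h\le\vartheta\osc_{D_r(X)}h .
\end{equation}

To prove (i), take $X=0$ and $b=\e/2$. The hypothesis of \eqref{dec} holds as long as the oscillation exceeds $\e$. So $r=\rho_0^j8^{-K}$ works when $2\Lambda\vartheta^j\le\e$.

We turn to (ii). We claim that, for some $\gamma>0$, all $X\in Q_{1/2}$ and all $r\le r_X$,
\begin{equation}\label{hold}
\osc_{Q_r^\Lambda(X)}h\le C\Big(\frac r{r_X}\Big)^{2\gamma}\osc_{D_{r_X}(X)}h .
\end{equation}
Note that $Q_r^\Lambda\subset D_r$. If $|\na v|\ge1/\Lambda$, then $\mathcal L$ is uniformly parabolic and \eqref{hold} is the De Giorgi--Nash theorem \cite{LSU}.

Suppose that $|h|\ge1/\Lambda$. Put $\lambda=|\na v(X)|$ and $\bar r=\min\{r_X,\lambda^q\}$. By \eqref{dec} with $b=1/\Lambda$,
\begin{equation}\label{hold1}
\osc_{D_r(X)}h\le C(r/r_X)^{2\gamma}\osc_{D_{r_X}(X)}h,\qquad\bar r\le r\le r_X .
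\end{equation}
We have $Q_{\bar r}^\lambda(X)\subset D_{\bar r}(X)$, and $|\na v|\le C\lambda$ there by \eqref{bal}. After normalizing, \eqref{DF} shows that $|\na v|\ge\lambda/2$ in $Q^\lambda_{\bar r/C}(X)$. The De Giorgi--Nash theorem now gives, after decreasing $\gamma$,
\[
\osc_{Q_r^\lambda(X)}h\le C(r/\bar r)^{2\gamma}\osc_{D_{\bar r}(X)}h,\qquad r\le\bar r .
\]
Since $Q_r^\Lambda\subset Q_r^\lambda$, this and \eqref{hold1} prove \eqref{hold}.

Let $H=\sup_Xr_X^2|h(X)-c|$, which is finite. For $Y\in D_{r_X}(X)$ we have $r_Y\ge2^{-K}r_X$. Hence $\osc_{D_{r_X}(X)}h\le CHr_X^{-2}$. Let $\theta\in(0,1)$. By the mean value theorem in $t$, at some point of $Q^\Lambda_{\theta r_X}(X)$ we have $|h-c|\le CE(\theta r_X)^{-2}$. Together with \eqref{hold} this gives
\[
r_X^2|h(X)-c|\le C\theta^{-2}E+C\theta^{2\gamma}H .
\]
Choosing $\theta$ small we find $H\le CE$. In particular $|h-c|\le CE$ in $Q_{1/4}$, and the last assertion follows from \eqref{hold} at the origin.
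\end{proof}

\section{Intrinsic scaling: Decay of the gradient vs decay of the excess}\label{sec:step}
In this section $u\in C(\overline{Q_1})$ is a weak solution of \eqref{pde}, independent of $x_n$, with
\begin{equation}\label{norm}
|\na u|\le1,\qquad|f|\le\delta\quad\text{in }Q_1,\qquad0<\delta\le\delta_0 .
\end{equation}
The small universal constants $\delta_0$ and $\kappa$ will be decreased finitely many times. This does not affect the other constants of the section.

\subsection{Approximation by regular solutions}
\begin{lem}\label{lem:app}
There is a regular solution $v$ in $Q_{1/2}$ with
\[
|u-v|\le2\delta,\qquad|\na u-\na v|\le C\delta^{\frac{\alpha_0}{1+\alpha_0}},\qquad|\na v|+|v_t|\le\Lambda_0,
\]
where $C$ and $\Lambda_0\ge8$ are universal.
\end{lem}

\begin{proof}
Work in the variables $(x_1,\dots,x_{n-1},t)$. For $\e\ge0$ let $v^\e$ solve
\[
v^\e_t=\dv\big((\e^2+|\na v^\e|^2)^{\frac{p-2}2}\na v^\e\big)
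\]
in the unit cylinder, with $v^\e=u$ on the parabolic boundary. By comparison, $|u-v^0|\le\delta$. For $\e>0$ the function $v^\e$ is smooth, and $v^\e\to v^0$ uniformly as $\e\to0$, see \cite[Section 5]{IJS} and \cite{JLM}. The function $v=v^\e+\e x_n$ solves $v_t=\pl v$ and has no critical points. For small $\e$ it satisfies $|u-v|\le2\delta$.

By \eqref{DF} the oscillations of $u$ and $v$ are universally bounded. The interior estimates and Theorem \ref{thm-LLYZ} bound $v_t$, as well as the $C^{\alpha_0}$ norms of $\na u$ and $\na v$, in $Q_{1/2}$. The bound for $\na u-\na v$ follows by interpolation.
\end{proof}

From now on $v$ denotes this function. Let $C_2\ge1$ be the constant in Proposition \ref{prop:lin}(i) for $\Lambda=\Lambda_0$. Fix $c_1\in(0,1)$ and $c_0$ with
\[
C_1\big((3c_1)^{1/q}+6c_1\big)\le\tfrac18,\qquad c_0=c_1(2C_2)^{-q}.
\]

\begin{lem}\label{lem:small}
Let $r\in(0,1/4)$ and suppose that $|v_t|\le3c_1$ in $D_r$. If $\theta\le r/2$ is small in terms of $r$, and $|\na u(0)|$ and $\delta$ are small in terms of $\theta$, then
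\[
|\na u|\le\tfrac12\theta^{1/q}\quad\text{in }B_\theta\times(-2\theta^{p'},0].
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:grad} with $R=r$ and $T=2\theta^{p'}$, in this cylinder
\[
|\na v|\le C_1|\na v(0)|+C_1\Lambda_0(\theta/r)^\sigma+\tfrac18\theta^{1/q}.
\]
Since $\sigma>1/q$, the middle term is at most $\theta^{1/q}/8$ for small $\theta$. Now use Lemma \ref{lem:app}.
\end{proof}

\subsection{Cases (A) and (B)}
\begin{lem}\label{lem:AB}
There are universal constants $\theta_1\in(0,1/4)$, $e_1>0$ and $C_3\ge1$ with the following property. Let $c\in\R$ and $E=E(u,Q_1,c)$. Assume that one of the following holds, and define $Q'$ accordingly:
\begin{itemize}
\item[(A)] $|\na u|\ge1/4$ in $Q_1$; \ $Q'=Q_{\theta_1}$.
\item[(B)] $|\na u(0)|\le\kappa$, \ $c_0/2\le|c|\le2c_0$ and $E\le e_1$; \ $Q'=D_{\theta_1}$.
\end{itemize}
Then there is $c'\in\R$ with
\begin{equation}\label{step}
|c'-c|\le C_3(E+\delta),\qquad E(u,Q',c')\le\tfrac12E+C_3\delta .
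\end{equation}
In case (B) we also have $|\na u|\le\theta_1^{1/q}$ in $Q'$.
\end{lem}

\begin{proof}
Put $c'=v_t(0)$. In $Q_{1/2}$ we have
\begin{equation}\label{vex}
|v(x,t)-v(x,s)-c(t-s)|\le E+4\delta .
\end{equation}
In case (A), $|\na v|\ge1/8$ if $\delta_0$ is small, so Proposition \ref{prop:lin}(ii) applies to $v$.

In case (B), let $r$ be given by Proposition \ref{prop:lin}(i) for $\e=c_0/8$. If $\kappa$ and $\delta_0$ are small, then $\osc_{D_r}v_t\le c_0/8$ and $|\na v|\le C_2r^{1/q}$ in $D_r$. If $e_1$ and $\delta_0$ are small, \eqref{vex} gives a point of $D_r$ where $|v_t-c|\le c_0/8$. Hence
\begin{equation}\label{range}
c_0/4\le|v_t|\le3c_0\le3c_1\quad\text{in }D_r .
\end{equation}
So Proposition \ref{prop:lin}(ii) applies, with a universal $\Lambda$, to $v$ normalized in $D_r$.

In both cases we obtain $|c'-c|\le C(E+\delta)$. Moreover, for all small $\theta$,
\[
|v_t-c'|\le C\theta^\gamma(E+\delta)\quad\text{in }D_\theta\supset Q_\theta,
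\]
with universal $C$ and $\gamma$. The excess of $u$ with respect to $c'$, in $Q_\theta$ or in $D_\theta$, is therefore at most $C\theta^\gamma(E+\delta)+4\delta\theta^{-2}$. Choose $\theta=\theta_1$ so small that $C\theta_1^\gamma\le1/2$ and that Lemma \ref{lem:small} applies with the radius $r$ above. This proves \eqref{step}. The last assertion follows from \eqref{range} and Lemma \ref{lem:small}, after decreasing $\kappa$ and $\delta_0$.
\end{proof}

\subsection{Case (C)}
Fix $e_0=\min\{e_1,c_0/(8C_3)\}$.

\begin{lem}\label{lem:C}
There are universal constants $\theta_2,\theta_3\in(0,1/4)$ such that, if $|\na u(0)|\le\kappa$, then one of the following holds.
\begin{itemize}
\item[(i)] For every $M\in[1/2,1]$ and $\lambda=(M\theta_2)^{1/q}$ we have $|\na u|\le\lambda$ in $Q_{\theta_2}^\lambda$.
\item[(ii)] There are $M\in[1,\Lambda_0/c_0]$ and $c$ with $|c|=c_0M$ such that, for $\lambda=(M\theta_3)^{1/q}$,
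\[
|\na u|\le\lambda\ \text{ in }Q_{\theta_3}^\lambda,\qquad E(u,Q_{\theta_3}^\lambda,c)\le e_0M .
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\theta_3$ be the radius given by Proposition \ref{prop:lin}(i) for $\e=e_0/2\le c_1$. That proposition applies if $\kappa$ and $\delta_0$ are small. Put $c=v_t(0)$.

If $|c|\le c_1$, then $|v_t|\le2c_1$ in $D_{\theta_3}$. Apply Lemma \ref{lem:small} with $r=\theta_3$ and a suitable $\theta=\theta_2$. For $M\in[1/2,1]$ we have $\lambda\ge\theta_2^{1/q}/2$, and the height of $Q^\lambda_{\theta_2}$ is at most $2\theta_2^{p'}$. This gives (i).

If $|c|>c_1$, let $M=|c|/c_0\ge(2C_2)^q$. Then $\lambda\ge2C_2\theta_3^{1/q}$ and $Q^\lambda_{\theta_3}\subset D_{\theta_3}$. In this cylinder $|\na v|\le\lambda/2$ and $|v_t-c|\le e_0/2$. Its height has a universal lower bound, so (ii) follows from Lemma \ref{lem:app} when $\delta_0$ is small.
\end{proof}

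\section{Continuity of \texorpdfstring{$\pl u$}{the p-Laplacian}: Proof of Theorem \ref{thm-A}}\label{sec:main}
Let $L\ge\max\{2,1/\delta_0\}$ be a large universal constant. Put $\lambda_0=1+\sup_{Q_{7/8}}|\na u|$, and fix $r_0\le1/8$ so that $M_0=\lambda_0^q/r_0\ge3L\Omega(1)$. Constants denoted by $C$ may now depend on the quantities listed in Theorem \ref{thm-A}.

Fix $X_0=(x_0,t_0)\in Q_{3/4}$ and let
\[
U(x,t)=u(x,t)-\int_{t_0}^tf(x_0,s)\,ds .
\]
Then $\na U=\na u$ and $|U_t-\pl U|\le\omega(|x-x_0|)$.

\medskip
\noindent\emph{Step 1) Construction of the cylinders.}
We define cylinders $\cQ_k=Q_{r_k}^{\lambda_k}(X_0)$ of height $T_k$, and speeds $\ell_k$. Write
\[
M_k=\frac{\lambda_k^q}{r_k},\qquad E_k=E(U,\cQ_k,\ell_k),\qquad\omega_k=\omega(r_k),\qquad\Omega_k=3\Omega(r_k).
\]
We shall have $r_{k+1}\le r_k/2$. By concavity of $\omega$ this implies $\sum_{j\ge k}\omega_j\le\Omega_k$. We maintain the inequalities
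\begin{equation}\label{inv}
\sup_{\cQ_k}|\na u|\le\lambda_k,\qquad M_k\ge L\Omega_k .
\end{equation}
They ensure that $U$, normalized in $\cQ_k$, satisfies \eqref{norm} with $\delta=\omega_k/M_k$.

Each index receives one of the types (A), (B), (C). The index $0$ has type (C), and $\ell_k=0$ for all indices of type (C). We pass from $k$ to $k+1$ by the following rules.

\begin{itemize}
\item[1.] \emph{Type (C), with $|\na u(X_0)|\le\kappa\lambda_k$.} Apply Lemma \ref{lem:C}. In case (i), put $r_{k+1}=\theta_2r_k$ and
\[
M_{k+1}=\max\{M_k/2,\,L\Omega_k\}\in[M_k/2,M_k],
\]
and give $k+1$ type (C). Otherwise (ii) provides $r_{k+1}=\theta_3r_k$, $M_{k+1}\in[M_k,\Lambda_0M_k/c_0]$ and $\ell_{k+1}$ with
\begin{equation}\label{entry}
|\ell_{k+1}|=c_0M_{k+1},\qquad E_{k+1}\le e_0M_{k+1}.
\end{equation}
Give $k+1$ type (B).

\item[2.] \emph{Type (B), with $|\na u(X_0)|\le\kappa\lambda_k$.} Apply Lemma \ref{lem:AB}(B), whose hypotheses are checked below. We get $r_{k+1}=\theta_1r_k$, $M_{k+1}=M_k$ and
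\begin{equation}\label{rec}
|\ell_{k+1}-\ell_k|\le C_3(E_k+\omega_k),\qquad E_{k+1}\le\tfrac12E_k+C_3\omega_k .
\end{equation}
Give $k+1$ type (B).

\item[3.] \emph{Type (B) or (C), with $|\na u(X_0)|>\kappa\lambda_k$.} Put $\lambda_{k+1}=2|\na u(X_0)|$, $\ell_{k+1}=\ell_k$ and $r_{k+1}=\theta_4r_k$. By \eqref{DF}, for a small universal $\theta_4$ we have $T_{k+1}\le T_k/4$, $M_{k+1}\ge M_k$ and
\begin{equation}\label{nondeg}
\lambda_{k+1}/4\le|\na u|\le\lambda_{k+1}\quad\text{in }\cQ_{k+1}.
\end{equation}
Also $E_{k+1}\le(T_k/T_{k+1})E_k\le CE_k$. Give $k+1$ type (A).

\item[4.] \emph{Type (A).} Apply Lemma \ref{lem:AB}(A). We get $r_{k+1}=\theta_1r_k$, $\lambda_{k+1}=\lambda_k$ and \eqref{rec}. Property \eqref{nondeg} is inherited. Give $k+1$ type (A).
\end{itemize}

All four rules preserve \eqref{inv}. It remains to justify rule 2. Let $i$ be the first index of type (B), and suppose that the rule has been applied at $i,\dots,k-1$. Then $M_k=M_i$ and $\sum_{j=i}^{k-1}\omega_j\le M_i/L$. If $L\ge2C_3/e_0$, then \eqref{entry} and \eqref{rec} give $E_k\le e_0M_k$. They also give
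\[
|\ell_k-\ell_i|\le C_3\Big(2E_i+(2C_3+1)\sum_{j=i}^{k-1}\omega_j\Big)
\le\Big(\frac{c_0}4+\frac{3C_3^2}L\Big)M_i\le\frac{c_0}2M_i
\]
if $L\ge12C_3^2/c_0$. Thus $c_0/2\le|\ell_k|/M_k\le2c_0$, as required.

The ratios $r_{k+1}/r_k$ and $T_{k+1}/T_k$ lie in $[a,1/2]$ for a universal $a\in(0,1/2)$. Define $\beta$ by $a^\beta=1/2$. The number $\lambda_k$ can increase only when the type changes. This happens at most twice, and each time the factor is bounded. Hence
\begin{equation}\label{height}
T_k\ge r_k^2/C .
\end{equation}

\medskip
\noindent\emph{Step 2) Convergence of the speeds.}
Let $P_0=M_0$ and $P_{k+1}=P_k/2+\Omega_k$. By induction $P_k\ge2\Omega_k$, so $P_k$ is nonincreasing.

If $k$ has type (C), then $M_k\le LP_k$ by rule 1, and $E_k\le CM_k$ by \eqref{DF}. If $m$ is the last index of type (C), then $|\ell_{m+1}|+E_{m+1}\le CM_m$. For $k>m$, \eqref{rec} holds with at most one exception, at which $\ell_{k+1}=\ell_k$ and $E_{k+1}\le CE_k$. It follows that $E_k\le CP_k$ for all $k$, and that
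\[
\sum_{j\ge k}|\ell_{j+1}-\ell_j|\le C(E_k+\Omega_k)\le CP_k\quad\text{for }k>m .
\]
For $k\le m$ the same sum is at most $CP_m\le CP_k$. If all indices have type (C), it is zero. In every case $\ell_k$ converges to a number $\ell(X_0)$, and
\begin{equation}\label{exp}
|\ell(X_0)|\le C,\qquad E(U,\cQ_k,\ell(X_0))\le CP_k .
\end{equation}

For $j\le k$ we have $2^{j-k}\le(r_k/r_j)^\beta$. Using the concavity of $\Omega$, and then integrating by parts, we get
\begin{equation}\label{P}
\begin{split}
P_k&=2^{-k}M_0+\sum_{j<k}2^{j+1-k}\Omega_j\\
&\le Cr_k^\beta\Big(1+\int_{r_k}^1\frac{\Omega(s)}{s^{1+\beta}}\,ds\Big)\le C\omega^*(r_k).
\end{split}
\end{equation}
In particular $P_k\to0$. Since $T_{k+1}\ge aT_k$, \eqref{exp} shows that $\ell(X_0)$ is the left derivative of $U(x_0,\cdot)$ at $t_0$.

\medskip
\noindent\emph{Step 3) Comparison of two points.}
Let $X=(x,t)$ and $Y=(y,s)$ be distinct points of $Q_{3/4}$, and let $d=d(X,Y)$. By \eqref{height} we can fix $K\ge2$ such that $r_k\ge Kd$ implies $T_k\ge2d^2$. Since $\ell$ is bounded, we may assume that $Kd\le r_0$.

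Let $i$ be the last index with $r_i(X)\ge Kd$, and $j$ the last index with $r_j(Y)\ge Kd$. Both radii are at most $Kd/a$. Since $\omega^*(r)/r$ is nonincreasing, \eqref{P} gives
\[
P_i(X)+P_j(Y)\le C\omega^*(d).
\]
The heights of the two cylinders need not be comparable. By symmetry we may assume that $\tau=T_i(X)\le T_j(Y)$. Choose $k\ge j$ with $T_{k+1}(Y)<\tau\le T_k(Y)$. The interval $I=(t-\tau,t]\cap(s-\tau,s]$ has length at least $\tau/2$, and
\[
\{y\}\times I\subset\cQ_i(X)\cap\cQ_k(Y).
\]
On this segment, the increments of the functions $U$ attached to $X$ and to $Y$ differ by at most $\omega(d)\tau$. Applying \eqref{exp} at both points we obtain
\[
\frac\tau2|\ell(X)-\ell(Y)|\le C\tau P_i(X)+C\frac\tau aP_k(Y)+\tau\omega(d).
\]
Since $P_k(Y)\le P_j(Y)$ and $\omega\le\Omega$, it follows that $|\ell(X)-\ell(Y)|\le C\omega^*(d)$.

\medskip
\noindent\emph{Step 4) Conclusion.}
The continuous function $u(x,t)-\int_0^tf(x,s)\,ds$ has the continuous left derivative $\ell$ in $t$. It is therefore continuously differentiable in $t$, and $\pl u=u_t-f=\ell$ in distributions. Since $\na u$ and $\ell$ are continuous, the identity $\pl u=\ell$ holds on every time slice. This proves \eqref{main1} in $Q_{3/4}$.

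Theorem \ref{thm-LO}(ii) now bounds $\na u(\cdot,t)$ in $C^{1/q}(B_{5/8})$. Since $u_t$ is bounded, comparison with difference quotients of step $r$ gives, for $x\in B_{1/2}$ and $r\le1/8$,
\[
|\na u(x,t)-\na u(x,s)|\le C\big(r^{1/q}+|t-s|/r\big).
\]
Taking $r=|t-s|^{1/p'}/8$ we get \eqref{main2}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
If $\omega(r)=Cr^\alpha$ with $\alpha<\beta$, then $\omega^*(r)\le Cr^\alpha$. It remains to treat $F=|\na u|^{p-2}\na u$.

Let $(x,t)\in Q_{1/2}$ with $\lambda=|\na u(x,t)|>0$, and put $r=\e\lambda^q$. For a small fixed $\e$, Step 4 shows that $V=u(x+r\,\cdot,t)/(\lambda r)$ satisfies $1/2\le|\na V|\le3/2$ in $B_1$. Moreover $\na V$ and $\pl V=\e\pl u(x+r\,\cdot,t)$ have bounded H\"older norms. The linear elliptic Schauder estimate gives $|D^2V(0)|\le C$, that is, $\lambda^{p-2}|D^2u(x,t)|\le C$.

Thus $F(\cdot,t)$ is continuous and has bounded derivative on the open set where it does not vanish. Hence it is Lipschitz continuous.
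\end{proof}

\section{Necessity of the Dini condition: Proof of Theorem \ref{thm-B}}\label{sec:example}
It is enough to take $n=1$. Put $\xi=|x|^{p'}/p'$. For each constant $\psi>0$ the function $\psi t+\psi^{1/q}\xi$ solves the homogeneous equation. We let $\psi$ grow slowly as the origin is approached.

Let $\chi(y)=\omega(e^{-2y})$. By concavity of $\omega$, this function changes by at most a factor $e^2$ on intervals of length one. Let $\psi(y)=K+\int_0^y\chi*\phi$, where $\phi$ is a standard mollifier. Then for $y\ge0$
\[
C^{-1}\chi\le\psi'\le C\chi,\qquad|\psi''|+|\psi'''|\le C\chi,\qquad\psi\le K+Cy .
\]
Since $\omega$ is not Dini, $\psi(y)\to\infty$ as $y\to\infty$. Fix $K\ge1$ so large that $\e=\psi'/\psi\le1/2$ for $y\ge0$.

For $(x,t)\ne0$ near the origin with $t\le0$, the equation
\[
e^{-y}=\psi(y)|t|+\psi(y)^{1/q}\xi
\]
has a unique solution $y>0$. It is a smooth function of $(\xi,t)$, and it tends to infinity at the origin. Define
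\[
u=\psi(y)t+\psi(y)^{1/q}\xi .
\]
Then $|u|\le e^{-y}$, so $u$ extends continuously to the origin. Put
\[
\zeta=e^y\psi^{1/q}\xi\in[0,1],\qquad J=1+\e\Big(1-\zeta+\frac\zeta q\Big),\qquad R=\frac{\e(p'\zeta-1)}J .
\]
Note that $|R|\le1/2$. Implicit differentiation gives $y_t=e^y\psi/J$ and $y_\xi=-e^y\psi^{1/q}/J$. Hence
\begin{equation}\label{ex}
u_t=\psi(1+R),\qquad|u_x|^{p-2}u_x=x\,\psi(1-R)^q .
\end{equation}
Write $\psi(1-R)^q=\psi+\psi'G(\e,\zeta)$, with $G$ smooth on $[0,1/2]\times[0,1]$. The quantities
\[
x\,y_x=-\frac{p'\zeta}J,\qquad x\,\zeta_x=p'\zeta+\zeta\Big(1+\frac\e q\Big)x\,y_x
\]
are also smooth functions of $(\e,\zeta)$, and $\psi'\e'=\e\psi''-\e^2\psi'$. The terms $\psi$ cancel in $f=u_t-\pl u$, and we find
\[
f=\psi'G_1(\e,\zeta)+\psi''G_2(\e,\zeta)
\]
with $G_1$ and $G_2$ smooth on $[0,1/2]\times[0,1]$.

Let $\varrho=e^{-2y}$, and set $\varrho=f=0$ at the origin. The space-time gradients of $y$ and $\zeta$ are bounded by $Ce^y\psi\le C/\varrho$. Therefore
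\[
|\na_{x,t}\varrho|\le C,\qquad|f|\le C\omega(\varrho),\qquad|\na_{x,t}f|\le C\omega(\varrho)/\varrho .
\]
Take two points at Euclidean distance $d$. If $\varrho\le d$ somewhere on the segment joining them, then $|f|\le C\omega(d)$ at both points. Otherwise $|\na_{x,t}f|\le C\omega(d)/d$ along the segment, by concavity. So $f$ has modulus of continuity $C\omega$.

Since $\psi\to\infty$ at the origin, \eqref{ex} shows that $u_t\to\infty$ there, and that $|u_x(x,0)|/|x|^{1/q}\to\infty$ as $x\to0$. Finally, normalizing $u$ in $Q_r$ with $r$ small gives a solution in $Q_1$ whose source has modulus of continuity $\omega$. \qed

\begin{thebibliography}{LLYZ}

\bibitem[An]{An} C. A. Antonini, \emph{Schauder estimates for quasilinear parabolic equations with general Orlicz growth}, arXiv:2610.27426.

\bibitem[ATU]{ATU} D. J. Ara\'ujo, E. V. Teixeira and J. M. Urbano, \emph{A proof of the $C^{p'}$-regularity conjecture in the plane}, Adv. Math. 316 (2017), 541--553.

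\bibitem[Br]{Br} A. Brandt, \emph{Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle}, Israel J. Math. 7 (1969), 254--262.

\bibitem[Ca]{Ca} L. A. Caffarelli, \emph{Interior a priori estimates for solutions of fully nonlinear equations}, Ann. of Math. 130 (1989), 189--213.

\bibitem[CM]{CM} A. Cianchi and V. Maz'ya, \emph{Second-order regularity for parabolic $p$-Laplace problems}, J. Geom. Anal. 30 (2020), 1565--1583.

\bibitem[DS]{DS} L. Damascelli and B. Sciunzi, \emph{Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations}, J. Differential Equations 206 (2004), 483--515.

\bibitem[D83]{DB83} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983), 827--850.

\bibitem[D93]{DB} E. DiBenedetto, \emph{Degenerate parabolic equations}, Springer, New York, 1993.

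\bibitem[DF]{DF} E. DiBenedetto and A. Friedman, \emph{H\"older estimates for nonlinear degenerate parabolic systems}, J. Reine Angew. Math. 357 (1985), 1--22.

\bibitem[IJS]{IJS} C. Imbert, T. Jin and L. Silvestre, \emph{H\"older gradient estimates for a class of singular or degenerate parabolic equations}, Adv. Nonlinear Anal. 8 (2019), 845--867.

\bibitem[JLM]{JLM} P. Juutinen, P. Lindqvist and J. J. Manfredi, \emph{On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation}, SIAM J. Math. Anal. 33 (2001), 699--717.

\bibitem[KY]{KY} T. Kim and H. Yun, \emph{H\"older continuity of the time derivative for parabolic $p$-Laplace equations}, arXiv:2612.42646.

\bibitem[Kn]{Kn} B. F. Knerr, \emph{Parabolic interior Schauder estimates by the maximum principle}, Arch. Rational Mech. Anal. 75 (1980), 51--58.

\bibitem[LSU]{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., Providence, 1968.

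\bibitem[LLYZ]{LLYZ} S.-C. Lee, Y. Lian, H. Yun and K. Zhang, \emph{Time derivative estimates for parabolic $p$-Laplace equations and applications to optimal regularity}, arXiv:2503.04384.

\bibitem[LO]{LO} T. Lee and J. Oh, \emph{Proof of the $C^{p'}$-regularity conjecture}, arXiv:2612.21067.

\bibitem[LZ]{LZ} Y. Li and Z. Zhao, \emph{Local regularity for solutions to singular and degenerate quasilinear parabolic equations}, arXiv:2610.37538.

\bibitem[Wa]{Wa} X.-J. Wang, \emph{Schauder estimates for elliptic and parabolic equations}, Chinese Ann. Math. Ser. B 27 (2006), 637--642.

\end{thebibliography}

\end{document}
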